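\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Analyticity of the Volume Density of Noncollapsed K\"ahler Limits with Lower Ricci Bounds and Applications to Tangent Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a noncollapsed Gromov-Hausdorff limit of complete K\"ahler manifolds of real dimension $n$ whose Ricci curvature is bounded below. We prove that every sublevel set of the volume density of $Y$ is a complex analytic subset. No polarization and no upper Ricci bound are assumed. The first application is a stratification which holds for all tangent cones at once: outside a countable union of subvarieties of complex dimension at most $j$, which has $\sigma$-finite $\cH^{2j}$ measure, every tangent cone splits off $\RR^{2j+2}$. The second is that tangent cones are unique outside a set of dimension at most $n-4$, which is sharp, and are mutually homeomorphic outside a set of dimension at most $n-6$. For K\"ahler limits this proves, in stronger form, both conjectures of Colding and Naber on nonuniqueness of tangent cones, as well as the related conjecture of Naber. Two of these three conjectures are known to fail for Riemannian limits.
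\end{abstract}

\section{Introduction}

Let $(M_\alpha,g_\alpha,p_\alpha)$ be complete K\"ahler manifolds of complex dimension $m\geq 2$, and real dimension $n=2m$, with
\begin{align}
\Ric(M_\alpha)\geq -g_\alpha\, ,\qquad \Vol(B_1(p_\alpha))\geq v>0\, ,
\end{align}
and suppose that $(M_\alpha,g_\alpha,p_\alpha)\stackrel{GH}{\rightarrow}(Y,d,p)$. We call $Y$ a noncollapsed K\"ahler limit. Writing $\mu=\cH^n$, the volume density at $x\in Y$ is
\begin{align}
\Theta(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{\Vol(B_r(0^n))}\in(0,1]\, .
\end{align}
It is lower semicontinuous and equals $1$ almost everywhere.

By \cite{ChC1}, \cite{ChC2}, each tangent cone at $x$ is a metric cone whose cross section has volume $\Theta(x)\Vol(S^{n-1})$. This does not use the K\"ahler condition. For Riemannian limits, Colding and Naber \cite{CN} showed that the tangent cones at one point need have little else in common. They can split off Euclidean factors of every dimension from $0$ to $n-2$, and they need not be homeomorphic. Let $\mathcal{NU}$ be the set of points with two nonisometric tangent cones, and $\mathcal{NH}$ the set of points with two nonhomeomorphic ones. Conjectures 1.1 and 1.2 of \cite{CN} are that
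\begin{align}\label{e:conj}
\dim\mathcal{NU}\leq n-3\, ,\qquad \dim\mathcal{NH}\leq n-5\, ,
\end{align}
where $\dim$ is Hausdorff dimension. Naber \cite[Conjecture 2.16]{N} conjectured further that, for each $k$, outside a set of dimension at most $k$ \emph{every} tangent cone splits off $\RR^{k+1}$.

Cheeger, Jiang and Naber \cite{CJN} proved that $\cH^{n-2}(\mathcal{NU})=0$, and Bru\`e, Pigati and Semola \cite{BPS} that $\mathcal{NH}$ is empty when $n=4$. On the other hand, Hu, Huang and Liu \cite{HHL1}, \cite{HHL2} have disproved Naber's conjecture and the first inequality in (\ref{e:conj}). In their examples, at each point of a compact set of dimension $n-2$, one tangent cone splits off $\RR^{n-2}$ and another contains no line.

A K\"ahler limit has more structure. It is a normal complex analytic space, by Donaldson and Sun \cite{DS} and Liu and Sz\'ekelyhidi \cite{LS} in the polarized case, and by Dai and Liu \cite{DL} in general. It is also shown in \cite{LS}, \cite{DL} that the metric singular set $\{\Theta<1\}$ is a countable union of subvarieties. With two-sided Ricci bounds the tangent cones are unique \cite{DL}, but with a lower bound alone they need not be, by an example of Karmakar \cite[Theorem 1.2]{K}. This leaves the following question.
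\begin{quote}
Does the complex structure of $Y$ control the metric geometry \emph{within} the singular set, and does it force the tangent cones at most singular points to agree?
\end{quote}
Our main result is that the one invariant shared by all tangent cones at a point obeys the analogue of Siu's theorem on Lelong numbers.

\begin{theorem}\label{t:main}
Let $Y$ be a noncollapsed K\"ahler limit. For every $c>0$ the set
$$Z_c=\{x\in Y:\Theta(x)\leq c\}$$
is a complex analytic subset of $Y$.
\end{theorem}

\begin{remark}
For compact polarized limits and $c<1$ it was known that $Z_c$ is \emph{contained} in a proper analytic subset \cite[Theorem 1.3]{LS}. For polarized K\"ahler-Einstein limits, Theorem \ref{t:main} follows from the identification of $\Theta$ with the normalized volume \cite{HS}, \cite{LX} and the semicontinuity theorem of Blum and Liu \cite{BL}.
\end{remark}

\begin{remark}
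A decreasing sequence of analytic sets is stationary on compact sets. Hence the values of $\Theta$ on a compact subset of $Y$ form a well ordered set.
\end{remark}

Theorem \ref{t:main} gives a stratification of $Y$ that is defined without choosing tangent cones.

\begin{definition}
For $-1\leq j\leq m-1$, let $\Sigma^j$ be the union of all irreducible components of complex dimension at most $j$ of the sets $Z_c$, $c\in\mathbb{Q}$.
\end{definition}

Thus $\Sigma^j$ is a countable union of subvarieties, and $\Sigma^{-1}=\emptyset$. The first application is that these sets govern the splitting of all tangent cones.

\begin{theorem}\label{t:split}
Let $Y$ be a noncollapsed K\"ahler limit and $0\leq j\leq m-1$. Then $\Sigma^j$ has $\sigma$-finite $\cH^{2j}$ measure, and at each $x\notin\Sigma^j$ every tangent cone splits off $\RR^{2j+2}$.
\end{theorem}

Taking $j=\lfloor k/2\rfloor$ gives Naber's conjecture for K\"ahler limits, for every $k$. It also follows that the Cheeger-Colding stratum of dimension $2j$ lies in a countable union of subvarieties of complex dimension at most $j$. The second application improves each inequality in (\ref{e:conj}) by one.

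\begin{theorem}\label{t:unique}
For a noncollapsed K\"ahler limit, $\mathcal{NU}\subseteq\Sigma^{m-2}$ and $\mathcal{NH}\subseteq\Sigma^{m-3}$. In particular
$$\dim\mathcal{NU}\leq n-4\, ,\qquad\dim\mathcal{NH}\leq n-6\, ,$$
where a negative bound means that the set is empty. The first bound is attained for every $m\geq2$.
\end{theorem}

For instance, a limit of K\"ahler surfaces has a unique tangent cone at all but countably many points.

To prove Theorem \ref{t:main} we attach to a point $x$, and to a weighted flag in a finite dimensional space of holomorphic functions, the growth rate of a Bergman kernel at $x$. Small density produces a flag with slow growth, large density forces fast growth for all flags, and slow growth is an analytic condition. Several of the ideas come from elsewhere. Projecting a degeneracy condition from a compact parameter space is the strategy of \cite{BL}. The convexity of Bergman kernels is due to Berndtsson \cite{B1}, and we use it in the spirit of \cite{BeL}. The entropy bound in Lemma \ref{l:wehrl} is modeled on Carlen's proof \cite{Ca} of the Wehrl-Lieb inequality. Finally, we rely on three results of the recent preprint \cite{DL}, which are stated in Section \ref{ss:structure}.

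\section{Proof of Theorem \ref{t:main}}

The theorem will follow from a separation statement.

\begin{lemma}\label{l:main}
Every point of $Y$ has a neighborhood $U$ with the following property. If $x_0\in U$ and $0<c<\Theta(x_0)$, then some analytic subset of $U$ contains $Z_c\cap U$ but not $x_0$.
\end{lemma}

The first four subsections prepare for the proof, which is given in the fifth. We write $dd^c=i\partial\bar\partial$ and normalize K\"ahler potentials by $dd^c\phi=2\omega$. Thus $|z|^2$ is a potential on $\CC^m$, and $\Delta\phi=4m$. We abbreviate plurisubharmonic to psh. We always work in a bounded part of $Y$, where $C^{-1}r^n\leq\mu(B_r)\leq Cr^n$ for $r\leq1$.

We use the standard analysis on $Y$, see \cite{ChC1}, \cite{ChC3}, \cite{BB}, \cite{Di}, \cite{J}. This includes Laplacian comparison, cutoff functions with bounded gradient and Laplacian, the mean value and weak Harnack inequalities, the gradient estimate for functions with constant Laplacian, and Gaussian bounds and convergence for heat kernels. For standard facts on currents and analytic sets we refer to \cite{D1}.

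\subsection{The complex structure}\label{ss:structure}

For a small $\epsilon(m)>0$ let $\cR=\{\Theta>1-\epsilon(m)\}$ and $\cS=Y\setminus\cR$. After passing to a subsequence of the $M_\alpha$ the following hold.

\begin{enumerate}
\item[(A)] \cite[Theorem 1.4, Proposition 2.4]{LS}. The open set $\cR$ is covered by balls on which holomorphic charts $z_\alpha$ of $M_\alpha$ converge uniformly to a homeomorphism $z$ onto an open subset of $\CC^m$, and on which K\"ahler potentials $\phi_\alpha$ converge uniformly. The maps $z$ form a holomorphic atlas, and the limits of the potentials define a closed positive current $\omega$ on $\cR$. If $\Theta(y)=1$, then $\omega$ has a potential on $B_r(y)$ which differs from $d(y,\cdot)^2$ by $o(r^2)$ as $r\to0$.

\item[(B)] \cite[Theorem 1.6]{DL}. With the sheaf $\cO$ of continuous functions that are holomorphic on $\cR$, the space $Y$ is a normal complex space of pure dimension $m$. The set $\{\Theta<1\}$ is a countable union of analytic subsets.

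\item[(C)] \cite[Proposition 15.2]{DL}. Locally there is an effective rational divisor which makes $Y$ a Kawamata log terminal pair. In particular, $Y$ has rational singularities.

\item[(D)] For every $x\in Y$ there is $r_x>0$ such that for each $r\leq r_x$ there is a holomorphic map $H:B_{2r}(x)\to\CC^{N_0}$ with
$$H(x)=0\, ,\qquad |H|\leq1\, ,\qquad |H|\geq c_*\ \text{ on }\ \overline{B}_r(x)\setminus B_{r/2}(x)\, .$$
The constants $N_0$ and $c_*>0$ are uniform on bounded sets. To obtain this, apply \cite[Theorem 1.1]{DL}, with separation parameter $1/4$, to rescaled balls of $M_\alpha$ and let $\alpha\to\infty$. The hypothesis there, closeness to a metric cone, holds at all small scales at $x$.

\item[(E)] \cite{CJN}. On bounded sets, $\mu(B_r(\cS))\leq Cr^2$.
\end{enumerate}

By (E) the closed set $\cS$ has locally finite $\cH^{n-2}$ measure and zero capacity. So it is removable for bounded harmonic and subharmonic functions. By (B) it is pluripolar in the complex analytic regular set $Y_{reg}$, so there it is removable for psh functions which are bounded above. Since $Y$ is normal, a continuous function which is psh on $\cR$ is therefore psh on $Y$, and so on every subvariety, see \cite[Section 1]{D3}.

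For a locally Lipschitz $u\geq0$ and a constant $A\geq0$, we write $\Delta\log u\geq-A$ to mean that $\Delta\log(u+\eta)\geq-A$ weakly for every $\eta>0$. This implies $\Delta u\geq-Au$, and hence
\begin{align}\label{e:mean}
u(y)\leq Cr^{-2m}\int_{B_r(y)}u\,d\mu\qquad\text{if } r\leq 1 \text{ and } Ar^2\leq10m\, .
\end{align}

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item In a holomorphic chart on $\cR$ we have $\mu=e^{-\chi}\lambda$, where $\lambda$ is Lebesgue measure and $dd^c\chi\geq-\omega$.
\item A holomorphic function $f$ on an open subset of $Y$ is harmonic, and so satisfies the gradient estimate. If $\psi$ is Lipschitz and $\Delta\psi\leq A$, then $\Delta\log(|f|^2e^{-\psi})\geq-A$.
\item If a holomorphic map $G$ to $\CC^N$ is $L$-Lipschitz, then on $\cR$
$$dd^c|G|^2\leq CL^2\omega\, ,\qquad\omega\wedge(dd^c|G|^2)^{m-1}\leq CL^{2m-2}\mu\, ,$$
with $C=C(m,N)$.
\end{enumerate}
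\end{lemma}

\begin{proof}
(1) In the chart $z_\alpha$ write the volume of $M_\alpha$ as $e^{-\chi_\alpha}\lambda$. The functions $\chi_\alpha+\phi_\alpha/2$ are psh. They are locally bounded above by the gradient estimate for $z_\alpha$, and they do not tend to $-\infty$ because the volumes are bounded. So a subsequence of $\chi_\alpha$ converges in $L^1_{loc}$ to some $\chi$, and $e^{-\chi}\in L^1_{loc}$ by Fatou's lemma. By openness \cite{B2} and the Demailly-Koll\'ar theorem \cite{DK}, $e^{-\chi_\alpha}\to e^{-\chi}$ in $L^1_{loc}$. Now use volume convergence.

(2) Near a point of $\cR$, $f$ is the uniform limit of the holomorphic functions $f\circ z^{-1}\circ z_\alpha$ on $M_\alpha$. Thus $f$ is harmonic and $\log(|f|^2+\delta)$ is subharmonic on $\cR$, and therefore across $\cS$. The inequality $\Delta v\geq-A$ is preserved by $(v_1,v_2)\mapsto\log(e^{v_1}+e^{v_2})$. Apply this to $v_1=\log(|f|^2+\delta)-\psi$ and $v_2=\log\eta$, and let $\delta\to0$.

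(3) On a small ball of radius $s$ the same approximations of $G$ have oscillation at most $3Ls$ for large $\alpha$. Hence their gradient is at most $CL$ on the ball of radius $s/2$. Both inequalities then hold on $M_\alpha$, and they pass to the limit in the chart.
\end{proof}

\subsection{K\"ahler potentials}

We need a potential for $\omega$ near points of $\cS$ as well. The use of a finite projection and of a resolution in the next proof follows ideas of \cite[Section 2]{DL}.

\begin{lemma}\label{l:potential}
Near each point of $Y$ there is a Lipschitz psh function $\phi$ with $\Delta\phi=4m$ and with $dd^c\phi=2\omega$ on $\cR$.
\end{lemma}

\begin{proof}
Choose a neighborhood $W$ that is embedded as an analytic subset of a Euclidean domain and admits a finite branched covering $F:W\to B$ of a ball in $\CC^m$. Let $D$ be the degree. By Lemma \ref{l:basic}(3), integration against $\omega$ over $W\cap\cR$ defines a positive current $T$ of bidimension $(m-1,m-1)$ in the ambient domain, with mass locally bounded by $C\mu$. It puts no mass on proper analytic subsets of $W$.

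The current $T$ is closed. Indeed, the support of $dT$ lies in $\cS$. If it were not empty, then by (B) and Baire's theorem a nonempty relatively open part of it would lie in a single proper analytic subset. This contradicts the Skoda-El Mir extension theorem.

Thus $F_*T=dd^cw$ for a psh function $w$ on $B$. The function $\psi=w\circ F$ satisfies $dd^c\psi\geq T$ away from the preimage of the branch locus, and hence on $W_{reg}$.

\vskip2mm
{\bf Step 1:} $w$ is finite everywhere.
\vskip2mm

Fix $a\in B$. For $x\in F^{-1}(a)$ let $W_s(x)$ be the component of $F^{-1}(B_s(a))$ that contains $x$. These sets cover $F^{-1}(B_s(a))$, and $W_s(x)$ shrinks to $x$ as $s\to0$.

Suppose that $W_s(x)\subseteq B_r(x)$ with $r\leq r_x$, and let $h$ be a component of the map $H$ in (D). It satisfies a monic equation of degree at most $D$, with coefficients that are holomorphic on $B_s(a)$ and bounded by $2^D$. By the Schwarz lemma, for small $\kappa$ the values of $h$ on $W_{\kappa s}(x)$ lie within $C\kappa^{1/D}$ of the roots of the equation at $a$. Since $W_{\kappa s}(x)$ is connected and $h(x)=0$, we get $|H|\leq C\kappa^{1/D}$ there. For a fixed small $\kappa$ this gives $W_{\kappa s}(x)\subseteq B_{r/2}(x)$. By iteration there is $\beta>0$ such that for small $s$
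$$W_s(x)\subseteq B_{C_xs^\beta}(x)\, .$$

Now take $r$ to be a large fixed multiple of $s^\beta$, so that the corresponding map $H$ has $|H|<c_*/2$ on $W_s(x)$. Put $v=\log(|F-a|^2+s^2)$. Then $|v|\leq C|\log s|$, and $dd^cv\geq C^{-1}s^{-2}dd^c|F|^2$ on $W_s(x)$. A cutoff function $\zeta$ of $|H|^2$ which is supported in $B_r(x)\cap\{|H|<c_*\}$ satisfies $\pm dd^c\zeta\leq Cdd^c|H|^2$. Integrating by parts $m-1$ times with nested cutoffs of this kind, and using Lemma \ref{l:basic}(3), we find
\begin{align*}
s^{2-2m}\int_{W_s(x)}T\wedge(dd^c|F|^2)^{m-1}&\leq C|\log s|^{m-1}\int_{B_r(x)}T\wedge(dd^c|H|^2)^{m-1}\\
&\leq C|\log s|^{m-1}s^{2\beta}\, .
\end{align*}
The right side is integrable against $ds/s$. Summing over $x\in F^{-1}(a)$ and applying the Jensen formula gives $w(a)>-\infty$.

\vskip2mm
{\bf Step 2:} $T$ has a potential which is finite everywhere.
\vskip2mm

Shrink $W$ to be Stein and contractible, and let $\pi:X\to W$ be a projective resolution which is an isomorphism over $W_{reg}$. The trivial extension $\tilde T$ of $T$ to $X$ is closed, and $0\leq\tilde T\leq dd^c(\psi\circ\pi)$. Hence a local potential $u$ of $\tilde T$ satisfies $u+u'=\psi\circ\pi$ with $u'$ psh. In particular $u$ is finite everywhere.

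On a curve contracted by $\pi$ the sum $u+u'$ is constant, so $u$ is harmonic on its normalization. The class $[\tilde T]$ therefore vanishes on all such curves. By (C) we have $H^1(X,\cO)=0$, and such curves span $H_2(X,\RR)$, see \cite[Section 12.1]{KM}. So $\tilde T$ is exact, and $\tilde T=dd^cu$ for a global psh function $u$ on $X$. Let $\phi=2u$ on $W\cap\cR$.

\vskip2mm
{\bf Step 3:} $\phi$ is Lipschitz.
\vskip2mm

On $W\cap\cR$ the function $\phi$ differs locally from the potentials in (A) by a pluriharmonic function, so $\Delta\phi=4m$ there. It is locally bounded above on $W$. Thus it extends as a subharmonic function with Riesz measure $4m\mu+\sigma$, where $\sigma\geq0$ is supported on $\cS$.

For $y\in W$ let $M(r)=\sup_{B_r(y)\cap\cR}\phi$. Since $u$ is finite on $\pi^{-1}(y)$, $M(r)$ has a finite limit as $r\to0$. Testing with a cutoff function and using the weak Harnack inequality gives
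$$\sigma(B_r(y))\leq Cr^{-2}\int_{B_{2r}(y)}(M(4r)-\phi)\,d\mu\leq Cr^{n-2}(M(4r)-M(r))=o(r^{n-2})\, .$$
This holds at every $y$, and $\cS$ has locally finite $\cH^{n-2}$ measure. Hence $\sigma=0$. So $\Delta\phi=4m$ on $W$, and $\phi$ is locally Lipschitz.
\end{proof}

\subsection{Bergman kernels}

Fix a point of $Y$ and connected Stein neighborhoods $U\Subset U'$ of it. Take them so small that a potential $\phi$ and a holomorphic embedding $z$ into Euclidean space are defined near $\overline{U'}$. This is the set $U$ of Lemma \ref{l:main}.

Removing a suitable hypersurface from $U$ or $U'$ leaves a Stein manifold with a nowhere vanishing holomorphic $m$-form. Holomorphic coordinates are Lipschitz, so $\lambda\leq C\mu$ locally on $Y_{reg}$. This has two consequences. First, $\chi+\phi$ is locally bounded above and so extends across $\cS$ as a psh function. Thus $e^{-\phi}\mu$ is given by a psh weight on the Stein manifold. Second, holomorphic functions which are square integrable for $\mu$ extend across the hypersurface, first on $Y_{reg}$ and then everywhere by normality.

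In particular the H\"ormander-Demailly estimate \cite{D2} takes the following form, on either $U$ or $U'$. Let $\Psi$ be psh and bounded above, and let $\zeta$ be a smooth cutoff function with $dd^c\Psi\geq A\,i\partial\zeta\wedge\bar\partial\zeta$. If $f$ is holomorphic near the support of $\zeta$, then there is a holomorphic $\tilde f$ with
\begin{align}\label{e:horm}
\int|\tilde f-\zeta f|^2e^{-\Psi-\phi}d\mu\leq\frac1A\int_{\mathrm{supp}\,d\zeta}|f|^2e^{-\Psi-\phi}d\mu\, .
\end{align}

For a bounded continuous function $\Phi$ on $U$ define
$$\cB(y;\Phi)=\sup\Big\{|f(y)|^2:f\in\cO(U),\ \int_U|f|^2e^{-\Phi-\phi}d\mu\leq1\Big\}\, .$$
This is positive and increasing in $\Phi$. It is continuous in $y$, and in $\Phi$ for the sup norm.

\begin{lemma}\label{l:psh}
Let $\Phi_\xi$ be bounded continuous functions on $U$ which depend continuously, in the sup norm, on a point $\xi$ of a complex manifold. Suppose that $\Phi_\xi(y)$ is psh in $(\xi,y)$. Then $\log\cB(y;\Phi_\xi)$ is subharmonic along every holomorphic disc in the variables $(\xi,y)$.
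\end{lemma}

\begin{proof}
This is Berndtsson's theorem \cite{B1}, and the proof of Guan and Zhou applies at singular points too. Let $(\xi(w),y(w))$ be holomorphic near $|w|\leq1$, and let $f$ be extremal at $w=0$. By the optimal $L^2$ extension theorem on Stein manifolds \cite{GZ}, $f$ extends to a holomorphic family $f_w$ such that the average of $\|f_w\|^2_{\xi(w)}$ over the disc is at most $1$. As above, the family extends across the hypersurface. The function $\log|f_w(y(w))|^2$ is subharmonic, and
$$\log|f_w(y(w))|^2\leq\log\cB(y(w);\Phi_{\xi(w)})+\log\|f_w\|^2_{\xi(w)}\, .$$
Averaging and applying Jensen's inequality gives the submean inequality.
\end{proof}

\begin{lemma}\label{l:peak}
\begin{enumerate}
\item Let $x_0\in U$, let $\sigma_k$ be extremal for $\cB(x_0;k\phi)$, and put $p_k=|\sigma_k|^2e^{-(k+1)\phi}$. Then the probability measures $p_k\mu$ converge to the point mass at $x_0$ as $k\to\infty$.
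\item Let $\rho_\ell=\sum_j|f_j|^2e^{-\ell\phi}$, where $f_j$ is an orthonormal basis of $\cO(U')\cap L^2(e^{-\ell\phi}\mu)$. Then $\rho_\ell\leq C_0\ell^m$ on $U$ for large $\ell$, and for almost every $y\in U$
$$\liminf_{\ell\to\infty}(\pi/\ell)^m\rho_\ell(y)\geq1\, .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $0\leq\zeta\leq1$ be a smooth function of $z$ which has small support and equals $1$ near $x_0$. Apply (\ref{e:horm}) to $\sigma_k$ with $\Psi=k\phi+m\log|z-z(x_0)|^2$. By Lemma \ref{l:basic}(3) we may take $A=k/C$. Since $z$ is Lipschitz, $|z-z(x_0)|^{-2m}$ is not integrable near $x_0$. So the resulting function $\tilde\sigma$ satisfies $\tilde\sigma(x_0)=\sigma_k(x_0)$ and $\|\tilde\sigma-\zeta\sigma_k\|^2\leq C/k$. By extremality $\|\tilde\sigma\|\geq1$. Hence $\int\zeta^2p_k\,d\mu\to1$.

(2) The number $\rho_\ell(y)$ is the supremum of $|f|^2e^{-\ell\phi}(y)$ over unit vectors $f$, so the upper bound follows from (\ref{e:mean}).

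For the lower bound let $\Theta(y)=1$, fix a large $R$, and put $r=R\ell^{-1/2}$. For large $\ell$ the ball $B_r(y)$ is contractible in $B_{4r}(y)$, by the Reifenberg theorem of \cite{ChC2}. So on $B_r(y)$ the difference of $\phi$ and the potential on $B_{4r}(y)$ given by (A) is $2\,\mathrm{Re}\,h$, with $h$ holomorphic. Then $f=e^{\ell h}$ satisfies
$$|f|^2e^{-\ell\phi}=e^{-\ell d(y,\cdot)^2+o(1)}\, ,\qquad\int_{B_r(y)}|f|^2e^{-\ell\phi}d\mu\leq(1+o(1))(\pi/\ell)^m\, .$$
Take $H$ from (D), and let $\zeta$ be a cutoff function of $|H|^2$ which is supported in $B_r(y)$ and equals $1$ on $B_{r/C}(y)$. Apply (\ref{e:horm}) on $U'$ with $\Psi=(\ell-1)\phi$ and $A=R^2/C$. The correction $\tilde f-\zeta f$ has squared norm at most $CR^{-2}\ell^{-m}$. It is holomorphic on $B_{\ell^{-1/2}}(y)$, so $|\tilde f-f|^2e^{-\ell\phi}\leq CR^{-2}$ at $y$ by (\ref{e:mean}). The lower limit is thus at least $1-C/R$, and $R$ is arbitrary.
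\end{proof}

\subsection{Entropy}

For a probability density $q$ let $\Ent(q)=-\int q\log q\,d\mu$. Let $h_t(y,\cdot)$ be the heat kernel, and define the Nash entropy
$$\cN(y,t)=\Ent(h_t(y,\cdot))-m\log(4\pi et)\, .$$
It is scale invariant. By the Gaussian bounds and the convergence of heat kernels, it is locally bounded in $y$, uniformly for $t\leq1$, and it is continuous under noncollapsed pointed convergence. At the vertex of a cone of density $\theta$ we have $h_t=\theta^{-1}(4\pi t)^{-m}e^{-r^2/4t}$, and so $\cN=\log\theta$. Consequently
\begin{align}\label{e:nash}
\lim_{t\to0}\cN(y,t)=\log\Theta(y)\, .
\end{align}

The closure of the set of all tangent cones at points of $U$ is a compact family of cones. On each of them $\cN(y,t)$ is bounded, is nonincreasing in $t$ by the Li-Yau inequality, and tends to $0$ almost everywhere as $t\to0$. On a cone of density $\theta$ we have $\pi^{-m}\int e^{-r^2}=\theta$. By Dini's theorem and scaling, there are numbers $\epsilon_K\to0$ such that for every $x\in U$ and every tangent cone $Y_x$ at $x$,
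\begin{align}\label{e:dini}
\pi^{-m}\int_{Y_x}e^{-r^2/K-\cN(\cdot,1/4)}=K^m\pi^{-m}\int_{Y_x}e^{-r^2-\cN(\cdot,1/(4K))}\leq(\Theta(x)+\epsilon_K)K^m\, .
\end{align}

The next two lemmas are the sharp inequalities through which the density enters the proof.

\begin{lemma}\label{l:sharp}
For every $\epsilon>0$ there is $\delta>0$ such that the following holds for $y\in U$ and $t\geq\delta^{-3}$. If $\Delta\log u\geq-(4m+\delta)t$ on $B=B_{\delta^{-1}t^{-1/2}}(y)$, then
$$u(y)\leq(1+\epsilon)(t/\pi)^me^{-\cN(y,1/(4t))}\int_Bu\,d\mu\, .$$
\end{lemma}

\begin{proof}
Rescale so that $t=1$, and normalize $\int_Bu=1$. We will choose, in this order, $R_1$ large, $\eta$ small, $R$ large and $\delta$ small. By (\ref{e:mean}) the function $v=\log(u+\eta)$ satisfies $\log\eta\leq v\leq C$ on $B_R(y)$.

Let $\zeta$ be a cutoff function which is supported in $B_R(y)$, equals $1$ on $B_{R/2}(y)$, and has $|\nabla\zeta|+|\Delta\zeta|\leq C/R$. Write $h_s=h_s(y,\cdot)$. Since $\int|\nabla h_s|\leq Cs^{-1/2}$,
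$$\frac{d}{ds}\int\zeta vh_s=-\int\langle\nabla v,\nabla(\zeta h_s)\rangle-\int v\big(2\langle\nabla\zeta,\nabla h_s\rangle+h_s\Delta\zeta\big)\geq-(4m+\delta)-\frac{C(\eta)}{R\sqrt s}\, .$$
With $h=h_{1/4}$ this gives
$$v(y)\leq\int\zeta vh+m+\delta+C(\eta)/R\, .$$
On $B_{R_1}(y)$ use $hv\leq h\log h+u+\eta-h$, and outside it use $v\leq C$. By the Gaussian bounds,
$$\int\zeta vh\leq-\Ent(h)+C\eta R_1^n+o(1)\, ,$$
where $o(1)\to0$ uniformly as $R_1\to\infty$. Since $\Ent(h)=m\log\pi+m+\cN(y,1/4)$, the lemma follows.
\end{proof}

\begin{lemma}\label{l:wehrl}
Let $p_k$ be as in Lemma \ref{l:peak}, and let $0<\theta<\Theta(x_0)$ and $\epsilon>0$. For all large $k$, every bounded measurable function $G\geq0$ on $U$ with $(k/\pi)^m\int_Ue^{-G}d\mu\leq\theta$ satisfies
$$\int_UG\,p_k\,d\mu\geq m+\log\frac{\Theta(x_0)}{\theta}-\epsilon\, .$$
\end{lemma}

\begin{proof}
Let $q$ be a compactly supported probability density with $\sqrt q$ Lipschitz, and put $I(q)=\int|\nabla q|^2/q$. We claim that for $T\leq1$
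\begin{align}\label{e:lsi}
\Ent(q)\geq\int\cN(\cdot,T)\,q\,d\mu+m\log(4\pi eT)-m\log\Big(1+\frac{TI(q)}{m}\Big)-CT\, .
\end{align}
It is enough to prove this on $M_\alpha$, because $\sqrt q$ is a uniform limit of functions on $M_\alpha$ with convergent energies \cite{ChC3}. Let $q_t$ be the heat flow of $q$ and $I(t)=I(q_t)$. Then $\frac{d}{dt}\Ent(q_t)=I(t)$, and the Bochner formula gives $I'\leq2I-I^2/m$. Hence
$$e^{-2t}I(t)\leq\frac{I(0)}{1+tI(0)/m}\leq\frac mt\, ,$$
and so $\Ent(q_T)-\Ent(q)\leq m\log(1+TI(0)/m)+CT$. By concavity, $\Ent(q_T)\geq\int\Ent(h_T(y,\cdot))q(y)$. This proves (\ref{e:lsi}).

Fix a Lipschitz cutoff function $0\leq\zeta\leq1$ which is supported in $U$ and equals $1$ near $x_0$, and put $q_k=\zeta^2p_k/\int\zeta^2p_k$. We have $\Delta\log p_k\geq-4m(k+1)$. Testing this against $\zeta^2p_k$ shows that $J=\int\zeta^2|\nabla p_k|^2/p_k$ satisfies $J\leq4m(k+1)+C\sqrt J$. Since $\int\zeta^2p_k\to1$, it follows that $I(q_k)\leq4mk(1+o(1))$. Apply (\ref{e:lsi}) to $q_k$, let $k\to\infty$, and then let $T\to0$. By Lemma \ref{l:peak}(1) and (\ref{e:nash}),
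$$\liminf_{k\to\infty}\big(\Ent(q_k)+m\log(k/\pi)\big)\geq m+\log\Theta(x_0)\, .$$
Finally, $\int Gq_k\geq\Ent(q_k)-\log\int_Ue^{-G}$ by Jensen's inequality, and $\int Gp_k\geq(\int\zeta^2p_k)\int Gq_k$.
\end{proof}

\subsection{Slopes}

\begin{proof}[Proof of Lemma \ref{l:main}]
Choose $c<c_0<c_1<c_2<\Theta(x_0)$, and put $\eta=\frac14\log(\Theta(x_0)/c_2)$. By Lemma \ref{l:wehrl} we can fix $k$ such that, for bounded measurable $G\geq0$,
\begin{align}\label{e:gibbs}
(k/\pi)^m\int_Ue^{-G}d\mu\leq c_2\quad\Longrightarrow\quad\int_UG\,p_k\,d\mu\geq m+3\eta\, .
\end{align}
Fix also $\epsilon\in(0,\frac12)$ with $c_1/(1-\epsilon)+\epsilon\leq c_2$.

Let $K$ be a large integer, to be fixed at the end, and put $\ell=kK$. By Lemma \ref{l:peak}(2) there are finitely many functions $f_1,\dots,f_N\in\cO(U')$, orthonormal in $L^2(e^{-\ell\phi}\mu)$, with the following properties. The function $\rho=\sum_j|f_j|^2e^{-\ell\phi}$ is at most $C_0\ell^m$ on $U$, and the set
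$$E=\{y\in U:\rho(y)\geq(1-\epsilon)(\ell/\pi)^m\}$$
satisfies $\mu(U\setminus E)\to0$ as $K\to\infty$. The number $N$ depends on $K$.

A \emph{weight} is a vector $a$ with $0\leq a_1\leq\dots\leq a_N$. For a weight $a$, for $g\in GL_N(\CC)$ and for $\tau\geq0$ put
$$\Phi^{a,g}_\tau=\max\Big\{k\phi\, ,\ \frac1K\log\Big(\frac1{C_0\ell^m}\sum_je^{Ka_j\tau}|(gf)_j|^2\Big)\Big\}\, .$$
If $g$ is unitary, then $\Phi^{a,g}_0=k\phi$. Regarding $\tau$ as the real part of a complex variable, Lemma \ref{l:psh} shows that $\log\cB(x;\Phi^{a,g}_\tau)$ is convex in $\tau$. So we can define the \emph{slope}
$$\gamma_a(x,g)=\lim_{\tau\to\infty}\frac1\tau\log\cB(x;\Phi^{a,g}_\tau)\in[0,a_N]\, .$$

Put $Z(a)=K^{-m}\sum_je^{-a_j}$. By truncating and rounding down the entries, we can choose a finite set $\mathcal A$ of weights with $Z\leq c_1$ such that each weight with $Z\leq c_0$ dominates some member of $\mathcal A$ entry by entry.

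\vskip2mm
{\bf Step 1:} Suppose that $c+\epsilon_K<c_0$. If $x\in Z_c\cap U$, then there are $a\in\mathcal A$ and a unitary $g$ with $\gamma_a(x,g)\leq m+m/K$.
\vskip2mm

Write $d_x=d(x,\cdot)$. On the span of the $f_j$ consider the positive definite Hermitian forms
$$Q_t(f)=\int_U|f|^2e^{-td_x^2}d\mu\, ,\qquad t\geq1\, .$$
They are real analytic in $t$. By Rellich's theorem they have real analytic eigenvalues $q_j(t)$ and eigenvectors $e_j(t)$, taken with respect to the inner product in which the $f_j$ are orthonormal. The functions $u_j=|e_j|^2e^{-td_x^2}/q_j$ are probability densities on $U$, and
$$b_j(t):=-\frac{tq_j'(t)}{Kq_j(t)}=\int_U\frac{td_x^2}K\,u_j\,d\mu\geq0\, .$$
By Jensen's inequality,
\begin{align}\label{e:jensen}
\sum_je^{-b_j(t)}\leq\int_Ue^{-td_x^2/K}\sum_ju_j\,d\mu\, .
\end{align}

At each point, $\sum_ju_j$ is the maximum of $|f|^2e^{-td_x^2}$ over all $f$ in the span with $Q_t(f)=1$. Also $\Delta d_x^2\leq4m+Cd_x$. So for fixed $R$, Lemmas \ref{l:basic}(2) and \ref{l:sharp} give
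$$\sum_ju_j\leq(1+o(1))(t/\pi)^me^{-\cN(\cdot,1/(4t))}\quad\text{on }B_{R/\sqrt t}(x)$$
as $t\to\infty$. The complement of this ball contributes at most $Ne^{-R^2/K}$ to (\ref{e:jensen}). Pass to tangent cones, use (\ref{e:dini}), and then let $R\to\infty$. The result is
$$\limsup_{t\to\infty}K^{-m}\sum_je^{-b_j(t)}\leq\Theta(x)+\epsilon_K<c_0\, .$$

Next define
$$a_j(\tau)=\frac1\tau\int_0^\tau b_j(e^s)\,ds=\frac1{K\tau}\log\frac{q_j(1)}{q_j(e^\tau)}\, .$$
By convexity of the exponential, $Z(a(\tau))\leq c_0$ for all large $\tau$. Hence there are $a\in\mathcal A$ and $\tau_i\to\infty$ such that, after reordering, $a_j(\tau_i)\geq a_j$ for all $i$ and $j$. Write $e_j(e^{\tau_i})=(g_if)_j$ with $g_i$ unitary. We may assume that $g_i\to g$.

Put $r_i=e^{-\tau_i/2}$. By (\ref{e:mean}), on $B_{r_i}(x)$ we have
$$|(g_if)_j|^2\leq Cr_i^{-2m}q_j(e^{\tau_i})\leq Ce^{(m-Ka_j)\tau_i}\, .$$
Thus $\Phi^{a,g_i}_{\tau_i}\leq m\tau_i/K+C$ on this ball. Using (\ref{e:mean}) once more, we see that
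$$\log\cB(x;\Phi^{a,g_i}_\tau)\leq(m+m/K)\tau+C$$
at $\tau=\tau_i$, with $C$ independent of $i$. The same bound holds at $\tau=0$, and by convexity it holds on $[0,\tau_i]$. Now fix $\tau$ and let $i\to\infty$.

\vskip2mm
{\bf Step 2:} If $K$ is large, then $\gamma_a(x_0,g)\geq m+\eta$ for every weight $a$ with $Z(a)\leq c_1$ and every unitary $g$.
\vskip2mm

Choose $A\geq1$ with $(k/\pi)^me^{-A}\mu(U)\leq\epsilon$, and put $\tau_0=\eta/A^2$. These do not depend on $K$. On $E$ define
$$w_j=\rho^{-1}|(gf)_j|^2e^{-\ell\phi}\, ,\qquad G=\sum_ja_jw_j\, .$$
Since $g$ is unitary, $\sum_jw_j=1$, and each $(gf)_j$ has norm one. Therefore
$$\int_Ee^{-G}d\mu\leq\sum_je^{-a_j}\int_Ew_j\,d\mu\leq\frac{(\pi/\ell)^m}{1-\epsilon}\sum_je^{-a_j}\leq\frac{c_1}{1-\epsilon}\,(\pi/k)^m\, .$$
So the function which equals $\min(G,A)$ on $E$ and $A$ on $U\setminus E$ satisfies the hypothesis of (\ref{e:gibbs}). Let $G_1$ equal $\min(G,A)$ on $E$ and $0$ on $U\setminus E$. For large $K$ we have $A\int_{U\setminus E}p_k\,d\mu\leq\eta$, and thus
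$$\int_UG_1\,p_k\,d\mu\geq m+2\eta\, .$$

On $E$ we have $\frac1K\log\sum_jw_je^{Ka_j\tau}\geq\tau G$, and $\rho/(C_0\ell^m)\geq e^{-C_1}$ with $C_1\geq0$ independent of $K$. Hence
$$\Phi^{a,g}_\tau-k\phi\geq\tau G_1-C_1/K\quad\text{on }U\, .$$
Using $\sigma_k$ as a test function we obtain
\begin{align*}
\log\cB(x_0;\Phi^{a,g}_{\tau_0})-\log\cB(x_0;k\phi)&\geq-\log\int_Ue^{-\tau_0G_1}p_k\,d\mu-\frac{C_1}K\\
&\geq\tau_0(m+2\eta)-\frac{\tau_0^2A^2}2-\frac{C_1}K\, .
\end{align*}
For large $K$ this is at least $\tau_0(m+\eta)$. The claim follows by convexity in $\tau$.

\vskip2mm
{\bf Step 3:} For every weight $a$ and every $\gamma_0\geq0$, the set
$$V_a=\{x\in U:\gamma_a(x,g)\leq\gamma_0\text{ for some unitary }g\}$$
is analytic.
\vskip2mm

Let $\pi:X\to U$ be a resolution. Choose $b>\max(a_N,\gamma_0)$ and put $s=(Kb)^{-1}$. For $0<|w|<1$ let $\tau=-s\log|w|^2$, and define
$$v(x,g,w)=\log\cB(\pi(x);\Phi^{a,g}_\tau)-b\tau\, ,\qquad (x,g)\in X\times GL_N(\CC)\, .$$
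By Lemma \ref{l:psh} this function is psh. It is locally bounded above near $w=0$, so it extends as a psh function across $w=0$.

We compute its Lelong number at $(x,g,0)$. Let $(x',g')$ be within distance $|w|$ of $(x,g)$ in local coordinates, and note that $|w|^2e^{Kb\tau}=1$. The square root of $\sum_je^{Ka_j\tau}|(gf)_j|^2$ changes by at most a constant when $g$ is replaced by $g'$. Because of the maximum with $k\phi$, it follows that $\Phi^{a,g'}_\tau=\Phi^{a,g}_\tau+O(1)$. Next, functions of unit norm for the weight $\Phi^{a,g}_\tau$ are locally bounded by $Ce^{b\tau/2}$. By the Cauchy estimates on $X$, the square root of $\cB$ changes by at most $C|w|e^{b\tau/2}\leq C$ between $x$ and $x'$. Since $\cB$ is bounded below, we conclude that
$$v(x',g',w)=v(x,g,w)+O(1)\, .$$
The function $v$ depends on $w$ only through $|w|$. So its supremum over the polydisc of radius $|w|$ about $(x,g,0)$ is
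$$v(x,g,w)+O(1)=\big(2s(b-\gamma_a(\pi(x),g))+o(1)\big)\log|w|\, .$$
The Lelong number is therefore $2s(b-\gamma_a(\pi(x),g))$. By Siu's theorem \cite{Si}, the set where $\gamma_a(\pi(x),g)\leq\gamma_0$ is analytic in $X\times GL_N(\CC)$.

Since the $a_j$ are nondecreasing, multiplying $g$ on the left by an invertible upper triangular matrix changes $\Phi^{a,g}_\tau$ by a term which is bounded uniformly in $\tau$. So the set descends to an analytic subset of $X\times\mathrm{Fl}$, where $\mathrm{Fl}$ is the compact manifold of complete flags in $\CC^N$. Every flag has a unitary representative, so the image of this subset in $U$ is $V_a$. It is analytic by Remmert's proper mapping theorem.

\vskip2mm
To finish, fix $K$ so large that Steps 1 and 2 apply and $m/K<\eta$, and take $\gamma_0=m+m/K$. The finite union $\bigcup_{a\in\mathcal A}V_a$ is analytic by Step 3. It contains $Z_c\cap U$ by Step 1, and it does not contain $x_0$ by Step 2.
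\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:main}, the set $Z_c\cap U$ is the intersection of all analytic subsets of $U$ that contain it. Any intersection of analytic subsets is analytic.
\end{proof}

\section{Application I}

In this section we prove Theorem \ref{t:split}. We need to know that a subvariety of complex dimension $j$ behaves like a set of real dimension $2j$ for the distance $d$, both in $Y$ and after blowing up.

Both facts come from one observation. Let $V$ be an analytic set of pure dimension $j\geq1$, let $x\in V$, and take $H$ from (D) at a small radius $r$. Then $H$ maps $V\cap B_r(x)\cap\{|H|<c_*\}$ properly to the ball $B_{c_*}(0)\subseteq\CC^{N_0}$. Its fibers are compact analytic subsets of a Stein space, so they are finite. Hence
\begin{align}\label{e:image}
H\big(V\cap B_r(x)\big)\cap B_{c_*}(0)\ \text{ is analytic of pure dimension $j$ and contains }0\, .
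\end{align}

\begin{lemma}\label{l:measure}
An analytic subset $V\subseteq Y$ of pure dimension $j$ has locally finite $\cH^{2j}$ measure.
\end{lemma}

\begin{proof}
We may assume that $j\geq1$ and work where a potential $\phi$ is defined. The Monge-Amp\`ere measure $\nu=(dd^c\phi)^j$ on $V_{reg}$ has locally finite mass on $V$, as one sees by pulling $\phi$ back to a resolution of $V$. By Lemma \ref{l:basic}(3) the continuous function $Cr^{-2}\phi-|H|^2$ is psh on $B_r(x)$, and hence on $V\cap B_r(x)$. By (\ref{e:image}) and Lelong's lower bound for the volume of an analytic set,
$$Cr^{-2j}\nu(B_r(x))\geq\int_{V\cap B_r(x)}(dd^c|H|^2)^j\geq C^{-1}\, .$$
This holds for every $x\in V$ and all sufficiently small $r$, with $C$ locally uniform. The Vitali covering lemma completes the proof.
\end{proof}

\begin{lemma}\label{l:spine}
Let $V$ be an analytic set of pure dimension $j$ through $x$, with $\Theta\leq\Theta(x)$ on $V$. Then every tangent cone at $x$ splits off $\RR^{2j}$.
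\end{lemma}

\begin{proof}
Let $Y_x$ be the tangent cone along a sequence $r_i\to0$, and write $Y_x=\RR^e\times C(X)$ with $e$ maximal. Suppose that points $y_i\in V$ converge to $y\in Y_x$. The volume ratio of every ball centered at $y$ is at most $\Theta(x)$, by Bishop-Gromov at the points $y_i$. It is also at least the asymptotic volume ratio of $Y_x$, which is $\Theta(x)$. By \cite{ChC1}, $Y_x$ is then a metric cone with vertex $y$. By cone splitting, $y$ lies in the Euclidean factor $\RR^e$.

The maps $H_i$ given by (D) at the radii $r_i$ are uniformly Lipschitz on the rescaled balls of radius $3/2$. A subsequence converges to a Lipschitz map $H_\infty$. Let $A_i$ be the analytic sets in (\ref{e:image}). By the previous paragraph, they accumulate only on the compact set $A=H_\infty(\RR^e\cap\overline B_1)$.

Suppose that $e<2j$. Then $\cH^{2j}(A)=0$. By \cite[Lemma 2]{Sh} there is a complex linear subspace $L\subseteq\CC^{N_0}$ of codimension $j$ with $\cH^1(A\cap L)=0$. So we can choose small balls $B''\subseteq L$ and $B'\subseteq L^\perp$ about the origin such that $A$ misses $\overline{B'}\times\partial B''$. For large $i$ the set $A_i$ misses it too. The projection $A_i\cap(B'\times B'')\to B'$ is then proper and has finite fibers. Its source is nonempty and has pure dimension $j$, so it is onto. In the limit, the projection of $A$ contains $B'$. This contradicts $\cH^{2j}(A)=0$.
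\end{proof}

\begin{proof}[Proof of Theorem \ref{t:split}]
The statement about measure follows from Lemma \ref{l:measure}.

Let $x\notin\Sigma^j$. By Theorem \ref{t:main} and the Noetherian property, the germ of $Z_c$ at $x$ is the same for all $c$ in some interval $(\Theta(x),c')$. Choose a rational $c$ in this interval and an irreducible component $V$ of $Z_c$ through $x$. For every other $c''$ in the interval, $Z_{c''}$ contains an open part of $V$, and so it contains $V$. Thus $\Theta\leq\Theta(x)$ on $V$. Since $x\notin\Sigma^j$, the dimension of $V$ is at least $j+1$. Now apply Lemma \ref{l:spine}.
\end{proof}

\section{Application II}

We now compare the different tangent cones at one point. We use the following theorem of Bru\`e, Pigati and Semola \cite{BPS}. If every tangent cone at a point of a noncollapsed Ricci limit of dimension $n\geq4$ has the form $\RR^{n-4}\times C(X^3)$, then the spaces $X^3$ that occur are all homeomorphic.

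\begin{proof}[Proof of Theorem \ref{t:unique}]
Let $x\notin\Sigma^{m-2}$. By Theorem \ref{t:split}, each tangent cone at $x$ is the product of $\RR^{n-2}$ with a two dimensional cone. Noncollapsed limits have no boundary \cite{ChC2}, so this is the cone over a circle. The length of the circle is $2\pi\Theta(x)$. Thus the tangent cone is unique, and $\mathcal{NU}\subseteq\Sigma^{m-2}$.

Let $x\notin\Sigma^{m-3}$. Then each tangent cone at $x$ splits off $\RR^{n-4}$, by Theorem \ref{t:split} if $m\geq3$ and trivially if $m=2$. By the theorem quoted above the tangent cones at $x$ are homeomorphic. So $\mathcal{NH}\subseteq\Sigma^{m-3}$. The dimension bounds follow from Theorem \ref{t:split}.

For sharpness, let $Y_0$ be the noncollapsed limit of K\"ahler surfaces in \cite[Theorem 1.2]{K}, and let $y_0\in Y_0$ be a point with two nonisometric tangent cones. The maximal Euclidean factor of a cone and its complement are determined up to isometry, so the two cones remain nonisometric after taking products with $\CC^{m-2}$. Hence, for the noncollapsed K\"ahler limit $Y_0\times\CC^{m-2}$, the set $\mathcal{NU}$ contains $\{y_0\}\times\CC^{m-2}$, which has dimension $n-4$.
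\end{proof}

\end{document}
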